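# Is there a Nyquist rate in hyperbolic space?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that both of Landau's necessary density conditions fail for bandlimited functions on real hyperbolic space, in every dimension at least two and for every compact spectral band. There are sets of interpolation of arbitrarily large lower Beurling density, and there are sets of sampling whose upper density is smaller than the Plancherel measure of the band. Hence no value of the density separates sampling from interpolation.

For interpolation we decompose the Paley–Wiener space into spaces of variable bandwidth in the sense of Gröchenig and Klotz and use the scattering theory of the potential $e^{2t}$. For sampling we combine the diagonal of the reproducing kernel with the method of interlacing polynomials. The second argument also shows that Seip's Nyquist rate for Cauchy wavelets fails for every regular wavelet outside the Cauchy family.

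## 1. Introduction

Consider the functions in $L^2(\mathbb R^n)$ whose Fourier transform is supported in a compact set $S$. By Landau's theorem [12], their stable reconstruction requires at least $|S|/(2\pi)^n$ samples per unit volume, and at most that many values can be prescribed freely. This number is the Nyquist rate. It equals the value of the reproducing kernel on the diagonal.

All these notions make sense on the hyperbolic space
$$\mathbb H=\{z=(x,y):x\in\mathbb R^d,\ y>0\},\qquad ds^2=\frac{dx^2+dy^2}{y^2},\qquad d\mu=\frac{dx\,dy}{y^{d+1}},\qquad d\ge1 .$$
Fix a compact set $\Lambda\subset[0,\infty)$ with nonempty interior. The *Paley–Wiener space* $PW_\Lambda$ is the spectral subspace of $(-\Delta-d^2/4)^{1/2}$ that belongs to $\Lambda$. It has a reproducing kernel $k(w,z)=k_z(w)$, and the constant $\kappa=k(z,z)$ is the Plancherel measure of $\Lambda$.

A set $X\subset\mathbb H$ is a *set of sampling* if $\sum_{z\in X}|f(z)|^2\asymp\|f\|^2$ on $PW_\Lambda$. It is a *set of interpolation* if $\{k_z:z\in X\}$ is a Riesz sequence. Its Beurling densities are
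$$D^-(X)=\liminf_{r\to\infty}\inf_z\frac{\#(X\cap B(z,r))}{\mu(B(z,r))},\qquad D^+(X)=\limsup_{r\to\infty}\sup_z\frac{\#(X\cap B(z,r))}{\mu(B(z,r))}.$$

Sufficiently dense separated sets are sets of sampling [15, 7], and there is a natural candidate for the critical density. Let $X$ be an orbit of a torsion-free cocompact lattice $\Gamma$. If $X$ is a set of sampling with canonical dual frame $\{g_z\}$, then integration of $\kappa=\sum_z k_z\overline{g_z}$ over a fundamental domain gives $\kappa\,\mu(\Gamma\backslash\mathbb H)=\langle k_z,g_z\rangle\le1$. For interpolation the inequality is reversed. So the Nyquist rate for lattices is $\kappa$.

> *Does Landau's theorem hold for arbitrary sets in hyperbolic space?*

To our knowledge this question has remained open. We answer it in the negative. For $\tau>0$ let $\Sigma_\tau$ be the union of the horospheres $\{y=e^{j\tau}\}$, $j\in\mathbb Z$.

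**Theorem 1.1 (Interpolation).** *Assume that $\Lambda$ contains an interval of length greater than $2\pi/\tau$. Then every separated subset of $\Sigma_\tau$ is a set of interpolation for $PW_\Lambda$. In particular, there are sets of interpolation with $D^-(X)$ arbitrarily large.*

**Theorem 1.2 (Sampling).** *Every space $PW_\Lambda$ has a set of sampling with $D^+(X)<\kappa$.*

Thus neither $\kappa$ nor any other number is a critical density. Theorem 1.1 concerns the lower density and Theorem 1.2 the upper density, so the conclusions persist for every density between $D^-$ and $D^+$. This includes Seip's densities [16], which up to normalization average the above quotients over $r$.

The proof of Theorem 1.2 also applies to wavelets in the Hardy space, which we write on the Fourier side. Let $d=1$. For a unit vector $\psi\in L^2(0,\infty)$ set
$$\psi_z(\xi)=y^{1/2}e^{-ix\xi}\psi(y\xi),\qquad C_\psi=\int_0^\infty|\psi(\xi)|^2\frac{d\xi}{\xi},\qquad \kappa_\psi=\frac1{2\pi C_\psi}.$$
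Seip proposed $\kappa_\psi$ as a Nyquist rate for wavelet frames; see the account in [1]. For the Cauchy wavelets $K\xi^{\alpha/2}e^{-\xi}$ he proved that it is one [16].

**Theorem 1.3 (Wavelets).** *Let $\psi$ be regular in the sense of Section 7 and not of the form $K\xi^ae^{-b\xi}$ with $K,a,b\in\mathbb C$. Then there is a frame $\{\psi_z:z\in X\}$ for $L^2(0,\infty)$ with $D^+(X)<\kappa_\psi$.*

**Methods.** Our starting point is the idea of Gröchenig and Klotz [9] to regard a spectral subspace of a Sturm–Liouville operator as a space of variable bandwidth, and to study it by a Liouville transform and scattering theory. A Fourier transform in $x$ splits $PW_{[0,\Omega]}$ into such spaces. At the horizontal frequency $\xi$, the local bandwidth in $t=\log y$ is $(\Omega^2-|\xi|^2e^{2t})_+^{1/2}$. In Euclidean space it would be $(\Omega^2-|\xi|^2)_+^{1/2}$, and large frequencies would be absent. In hyperbolic space every frequency recovers the full bandwidth as $t\to-\infty$. This is why a horosphere can carry an arbitrarily high density of data.

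The density theorem of [9] compares a frame with the continuous resolution of the identity, following Nitzan and Olevskii [14]. We use this comparison to construct frames. A finite cluster of points accounts for a part of the diagonal $k(w,w)$. If that part lies higher than the cluster, in the mean with weight $y^d$, then the cluster saves more density than it costs. The rest of the diagonal is discretized almost without loss, by a variant of the barrier arguments of Batson, Spielman and Srivastava [2] and of Marcus, Spielman and Srivastava [13].

**Related work.**

1. *Density theorems.* Landau's theorem has been extended to variable bandwidth [9], to elliptic operators on $\mathbb R^n$ [10], and to abstract reproducing kernel spaces [8]. These arguments need annuli that are negligible compared with balls, which excludes $\mathbb H$. The lack of density results on manifolds is noted in [9].

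2. *Bergman spaces and Fuchsian groups.* Seip's theorem [16] shows that exponential volume growth alone does not rule out a Nyquist rate. Abreu and Speckbacher [1] obtain the rate $\kappa_\psi$ for Laguerre wavelets and orbits of Fuchsian groups.

3. *Affine density.* Examples show that there is no critical density common to all wavelets [6, 11]. Theorem 1.3 concerns each wavelet separately.

4. *Frames near the critical density.* Bownik and van Velthoven [5] construct exponential frames with density arbitrarily close to Landau's bound. In hyperbolic space we also need to prescribe the number of points in each box of a partition.

5. *Mass transport.* That bounded displacements can change densities in a nonamenable space goes back to Block and Weinberger [4]. Our weight $y^d$ plays the role of the modular function in [3].

**Organization.** Sections 2 and 3 contain the spectral theory and the basic properties of $PW_\Lambda$. Section 4 treats a discrete toy example. The three theorems are proved in Sections 5, 6 and 7. The proofs of two fundamental lemmas are postponed to Section 8.

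## 2. Spectral theory of the exponential potential

On functions $e^{i\xi\cdot x}u(y)$ the operator $-\Delta$ acts by the Sturm–Liouville expression $-y^{d+1}(y^{1-d}u')'+|\xi|^2y^2u$. The Liouville transform $u\mapsto e^{-dt/2}u(e^t)$ turns $-\Delta-d^2/4$ into $-\partial_t^2+|\xi|^2e^{2t}$. This is a translate of $-\partial_t^2+e^{2t}$, which is diagonalized by the Kontorovich–Lebedev transform. The generalized eigenfunctions are the Macdonald functions $K_{i\lambda}(e^t)$, and the spectral measure is
$$d\rho(\lambda)=2\pi^{-2}\lambda\sinh(\pi\lambda)\,d\lambda .$$

Consequently $PW_\Lambda$ is unitarily equivalent to $L^2(\mathbb R^d\times\Lambda,(2\pi)^{-d}d\xi\,d\rho)$, and under this equivalence
$$k_{(x,y)}\ \longleftrightarrow\ y^{d/2}e^{-i\xi\cdot x}K_{i\lambda}(|\xi|y).\tag{2.1}$$

We need the classical formula [17]
$$K_{i\lambda}(r)=\int_0^\infty e^{-r\cosh u}\cos(\lambda u)\,du\tag{2.2}$$
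and two estimates. They hold locally uniformly in the half-strip $\operatorname{Re}\lambda>0$, $|\operatorname{Im}\lambda|<1/2$:
$$K_{i\lambda}(e^t)=a(\lambda)e^{i\lambda t}+a(-\lambda)e^{-i\lambda t}+O(e^t)\quad(t\le0),\qquad K_{i\lambda}(e^t)=O(e^{-e^t})\quad(t\ge0).\tag{2.3}$$
Here $a(\lambda)=2^{-1-i\lambda}\Gamma(-i\lambda)$. The first estimate comes from the power series of $K_{i\lambda}$, and the second from (2.2). The functions $a(\pm\lambda)$ are holomorphic and free of zeros in the half-strip. Their quotient is the reflection coefficient of the potential.

## 3. Basic properties of Paley–Wiener functions

Let $o=(0,1)$. The maps $g(z)=sz+(x,0)$, with $s>0$ and $x\in\mathbb R^d$, are isometries, and we call them *affine*. For a family $X$ of points, possibly with repetitions, let $n(X)$ be the maximal number of its members in a unit ball. A finite set $F$ is *independent* if its kernels are linearly independent. We write $P_F$ for the orthogonal projection onto their span.

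**Proposition 3.1.** *The space $PW_\Lambda$ has the following properties.*

**(P0)** *The kernel is continuous, and $k(gz,gw)=k(z,w)$ for affine $g$.*

**(P1)** *$\sum_{z\in X}|f(z)|^2\le C\,n(X)\|f\|^2$ for all $f$ and all families $X$.*

**(P2)** *For every independent $F$ and $\varepsilon>0$ there is an $R$ such that $\sum_iP_{g_iF}\le(1+\varepsilon)I$ whenever the $g_i$ are affine and the points $g_io$ are $R$-separated.*

*Proof.* The kernel is a smooth real function that depends only on the distance, which gives (P0).

The Plancherel measure $\nu$ has a continuous density of polynomial growth. Given $\eta>0$, we can therefore find an even Schwartz function $m\ge1_\Lambda$ with compactly supported Fourier transform and $\int(m-1_\Lambda)\,d\nu<\eta$. To do so, take the indicator of a small neighborhood of $\Lambda\cup-\Lambda$, convolve it with a nonnegative bandlimited approximate identity, and multiply by a constant slightly larger than one.

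Let $k^m$ be the kernel of $m((-\Delta-d^2/4)^{1/2})$. The difference $k^m-k$ is positive semidefinite, and hence $|k^m-k|<\eta$. By finite propagation speed, $k^m(z,w)=0$ when $\operatorname{dist}(z,w)$ is large.

Thus the Gram matrix of $\{k_z\}_{z\in X}$ is dominated by a matrix with bounded entries and at most $Cn(X)$ nonzero entries in each row. This gives (P1).

For $X=\bigcup g_iF$ and large $R$, the dominating matrix is block diagonal. If $\eta$ is small, each block is at most $1+\varepsilon$ times the Gram matrix of $F$. Hence $\|\sum u_i\|^2\le(1+\varepsilon)\sum\|u_i\|^2$ for $u_i\in\operatorname{ran}P_{g_iF}$, which is equivalent to (P2). ∎

## 4. A toy example

The mechanism of Theorem 1.1 is already visible on the tree of degree $q+1\ge3$. Fix an end, so that every vertex has one parent and $q$ children.

Take a vertex $v$ and a nonzero function of mean zero on its children. Extend it to the $n$-th generation below $v$ by inheritance, and normalize it to a unit vector $e_n$. The adjacency operator maps $e_n$ to $\sqrt q\,(e_{n-1}+e_{n+1})$, where $e_0=0$. The space $\ell^2$ of the tree is an orthogonal sum of such chains.

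In each chain, the spectral subspace for $\{2\sqrt q\cos\lambda:0\le\lambda\le\Omega\}$ consists of the sequences $\int_0^\Omega F(\lambda)\sin(n\lambda)\,d\lambda$. Let $X$ consist of every $N$-th generation. It meets each chain in a progression $n=s+Nj$, $j\ge0$, with $1\le s\le N$. The symmetrized progression has density $1/N$. By the Beurling–Kahane theorem, $X$ is a set of interpolation when $N>\pi/\Omega$.

So one can interpolate on about the fraction $\Omega/\pi$ of all generations, although the Plancherel measure of the band is only $O(\Omega^3)$.

## 5. Dense sets of interpolation

In the continuous case each fiber has a classically forbidden region, and the following lemma takes care of it. Put $\omega(t)=(1+e^t)^{-d-1}$.

**Lemma 5.1 (Interpolation for variable bandwidth).** *Let $\Lambda_0\subset(0,\infty)$ be a compact interval of length greater than $2\pi/\tau$. For every $S\in\mathbb R$ and $\eta>0$ there is a constant $C$ such that, for all $s\in\mathbb R$, $s_j=s+j\tau$, and all finitely supported $(c_j)$,*
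$$\sum_{s_j\le S}|c_j|^2\le C\int_{\Lambda_0}\Big|\sum_jc_jK_{i\lambda}(e^{s_j})\Big|^2d\lambda+\eta\sum_j\omega(s_j)|c_j|^2 .$$

The point is that $S$ may lie arbitrarily deep in the forbidden region while $\tau$ stays fixed. The proof is in Section 8.

*Proof of Theorem 1.1.* Let $X\subset\Sigma_\tau$ be separated, and write
$$X=\{(e^{j\tau}x,e^{j\tau}):j\in\mathbb Z,\ x\in X_j\}.$$
The sets $X_j\subset\mathbb R^d$ are separated uniformly in $j$. For finitely supported coefficients $c=(c_{j,x})$ put $\sigma_j(\xi)=\sum_{x\in X_j}c_{j,x}e^{-i\xi\cdot x}$.

Exponentials with separated frequencies satisfy an upper Riesz bound on every unit cube and a lower Riesz bound on a sufficiently large ball. The constants and the radius depend only on $d$ and the separation (the Ingham–Kahane inequalities [18]). Hence there are $S,A,B>0$, independent of $j$, such that
$$A\sum_x|c_{j,x}|^2\le\int_{|\xi|\le e^S}|\sigma_j|^2d\xi,\qquad\int_{\mathbb R^d}\frac{|\sigma_j|^2}{(1+|\xi|)^{d+1}}\,d\xi\le B\sum_x|c_{j,x}|^2 .\tag{5.1}$$

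Let $f=\sum c_{j,x}k_{(e^{j\tau}x,\,e^{j\tau})}$. By (2.1),
$$(2\pi)^d\|f\|^2=\int_{\mathbb R^d}\int_\Lambda\Big|\sum_je^{dj\tau/2}\sigma_j(e^{j\tau}\xi)\,K_{i\lambda}(|\xi|e^{j\tau})\Big|^2d\rho(\lambda)\,d\xi .$$

Choose $\Lambda_0\subset\Lambda$ as in Lemma 5.1. The density of $\rho$ is bounded below on $\Lambda_0$. Apply the lemma with $s=\log|\xi|$, $c_j=e^{dj\tau/2}\sigma_j(e^{j\tau}\xi)$ and $\eta=A/(2B)$, and integrate over $\xi$. After the substitution $\xi\mapsto e^{-j\tau}\xi$ in the $j$-th terms, (5.1) gives
$$A\|c\|^2\le C\|f\|^2+\tfrac12A\|c\|^2 .$$
This is the lower Riesz bound. The upper bound is (P1).

For the last assertion take $X_j=b\mathbb Z^d$ with small $b$, and let $r_0=1+\tau/2$. Every ball of radius $r_0$ contains at least $c_db^{-d}$ points of $X$. Integrating over the centers in $B(z,r-r_0)$, we obtain
$$c_db^{-d}\mu(B(z,r-r_0))\le\mu(B(o,r_0))\,\#(X\cap B(z,r)).$$
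Since $\mu(B(z,r))\sim Ce^{dr}$, it follows that $D^-(X)\ge c(d,\tau)\,b^{-d}$. Now let $b\to0$. ∎

## 6. Sampling below the Plancherel density

### 6.1. Beurling density and boxes

Fix $\tau,\ell>0$. Partition each slab $H_j=\{e^{j\tau}\le y<e^{(j+1)\tau}\}$ into *boxes* $\Pi$ whose bases are cubes of side $\ell e^{j\tau}$. All boxes are affine images of each other, and their volume is
$$V=\ell^d(1-e^{-d\tau})/d\le\tau\ell^d .$$

**Lemma 6.1.** *If $X$ is obtained by choosing at most $n$ points from each closed box, then $D^+(X)\le e^{d\tau}n/V$.*

*Proof.* Let $z=(x_0,y_0)$. The slice of $B(z,r+\tau)$ at height $y$ is a Euclidean ball $|x-x_0|<\varrho(y)$, and it is empty unless $|\log(y/y_0)|<r+\tau$.

Let $W$ be the union of the closed boxes that meet $B(z,r)$. Every $(x,y)\in W$ lies in this range of heights and satisfies $|x-x_0|\le\varrho(y)+\sqrt d\,\ell y$. Minkowski's inequality in $L^d(dy/y)$ gives
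$$\mu(W)^{1/d}\le\mu(B(z,r+\tau))^{1/d}+C\ell\,(r+\tau)^{1/d}.$$
Hence $\mu(W)\le(e^{d\tau}+o(1))\,\mu(B(z,r))$, uniformly in $z$. Finally, $\#(X\cap B(z,r))\le n\mu(W)/V$. ∎

### 6.2. A selection lemma

**Lemma 6.2.** *For every $m\in(0,1)$ there are $N_0$ and $c>0$ with the following property. Let $N\ge N_0$, and let $T,A_1,\dots,A_n$ be positive semidefinite matrices with*
$$T+\sum_jA_j\ge I,\qquad\operatorname{tr}A_j\le mN .$$
*Let $v_j$ be finitely supported random vectors with $\mathbb E\,v_jv_j^*=A_j/N$. Then there are values $v_{j,1},\dots,v_{j,N}$ of each $v_j$ such that $T+\sum_{j,l}v_{j,l}v_{j,l}^*\ge cI$.*

The proof is in Section 8. It is essential that $m$ may be arbitrarily close to one.

### 6.3. A criterion

We write $y_z$ for the height of $z$ and set $p_F(w)=\|P_Fk_w\|^2$. Equivalently, $p_F=\sum|e|^2$, where $e$ runs through an orthonormal basis of $\operatorname{ran}P_F$.

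**Proposition 6.3.** *Let $\mathcal H\subset L^2(\mathbb H,\mu)$ be a closed reproducing kernel subspace with (P0)–(P2), and let $\kappa=k(o,o)$. Suppose that some independent set $F$ satisfies*
$$\int_{\mathbb H}p_F(w)\,y_w^d\,d\mu(w)>\sum_{z\in F}y_z^d .\tag{6.1}$$
*Then $\mathcal H$ has a set of sampling with $D^+(X)<\kappa$.*

*Proof.* Let $S$ be the right-hand side of (6.1). Choose $\varepsilon,\gamma>0$ and a compact set $K$ such that
$$(1+\varepsilon)^{-1}\int_Kp_F\,y^d\,d\mu\ge S+3\gamma .$$
Let $R$ be given by (P2).

*Step 1: Clusters.* Let $0<\tau,\delta\le1$ and $b=(\delta\tau)^{-1/d}$. Tile each horosphere $y=e^{j\tau}$ by Euclidean cubes of side $be^{j\tau}$. We claim that for a suitable $\delta=\delta(R,d)$, independent of $\tau$, one can select a point in every cube so that the selected points are $R$-separated.

Enumerate the cubes and select successively. A cube $Q$ of level $j$ is within distance $R$ of at most $2R/\tau+1$ levels, and of at most $C_R$ cubes in each of them. Each point selected earlier excludes from $Q$ a Euclidean volume of at most $C_Re^{dj\tau}$. The excluded volume is thus at most $C_R'e^{dj\tau}/\tau$, whereas $|Q|=e^{dj\tau}/(\delta\tau)$. This proves the claim, and we fix such a $\delta$.

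Write the selected points as $g_io$ with affine $g_i$, and set
$$Y=\bigcup_ig_iF,\qquad T=(1+\varepsilon)^{-1}\sum_iP_{g_iF}.$$
Then $0\le T\le I$. Counting the points of $Y$ with multiplicity, we also have
$$\langle Tf,f\rangle\le C_F\sum_{z\in Y}|f(z)|^2 .\tag{6.2}$$

*Step 2: The balance in a box.* Put $M=(\ell/b)^d=\delta\tau\ell^d\ge\delta V$. We claim that, for small $\tau$ and then large $\ell$, every box satisfies
$$\#(Y\cap\Pi)\le(S+\gamma)M,\qquad\int_\Pi\langle Tk_w,k_w\rangle\,d\mu(w)\ge(S+2\gamma)M .\tag{6.3}$$

After a dilation we may assume that $\Pi\subset H_0$. Only finitely many levels $j$ enter the following count. For each of them, the number of selected points over the base of $\Pi$ is $(1+o(1))Me^{-dj\tau}$ as $\ell\to\infty$, uniformly in $\Pi$. This remains true if the base is enlarged or shrunk by a fixed margin.

For $z\in F$, the point $g_iz$ lies in $H_0$ only for the level with $1\le e^{j\tau}y_z<e^\tau$. For this level $e^{-dj\tau}\le y_z^d$. This gives the first inequality.

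For the second we use $p_{g_iF}=p_F\circ g_i^{-1}$ and keep only those $i$ for which $g_iK$ lies over the base of $\Pi$. Since $e^{-dj\tau}\ge e^{-d\tau}y^d$ on $H_{-j}$, the integral is at least
$$\frac{(1-o(1))M}{1+\varepsilon}\sum_je^{-dj\tau}\int_{K\cap H_{-j}}p_F\,d\mu\ \ge\ (1-o(1))\,e^{-d\tau}(S+3\gamma)M .$$
This proves (6.3).

*Step 3: Discretization of the remainder.* Let $u_w=(I-T)^{1/2}k_w$ and $A_\Pi=\int_\Pi u_wu_w^*\,d\mu(w)$. The resolution of the identity $\int k_wk_w^*\,d\mu=I$ and (6.3) give
$$T+\sum_\Pi A_\Pi=I,\qquad\operatorname{tr}A_\Pi\le\kappa V-(S+2\gamma)M .$$
Fix $m<1$ and put
$$N=N_0(m)+\big\lceil m^{-2}\big(\kappa V-(S+2\gamma)M\big)\big\rceil .$$

Let $E\subset\mathcal H$ be a finite-dimensional subspace with orthogonal projection $P_E$. After compression to $E$, finitely many boxes already give $T+\sum A_\Pi\ge mI$. We apply Lemma 6.2 to the compressions of $T/m$ and $A_\Pi/m$. The random vectors are $(V/(mN))^{1/2}P_Eu_w$, with $w$ uniformly distributed in $\Pi$. By Carathéodory's theorem, this distribution can be replaced by a finitely supported one on $\overline\Pi$ without changing the covariance.

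Choosing points arbitrarily in the remaining boxes, we obtain $w_{\Pi,1},\dots,w_{\Pi,N}\in\overline\Pi$ such that
$$cm\|f\|^2\le\langle Tf,f\rangle+\frac VN\sum_{\Pi,l}\big|\big((I-T)^{1/2}f\big)(w_{\Pi,l})\big|^2\tag{6.4}$$
for all $f\in E$.

By (P1), $\sum_\Pi\max_{\overline\Pi}|g|^2<\infty$ for every $g\in\mathcal H$. So for fixed $f$, (6.4) defines a closed subset of the compact space $\prod_\Pi\overline\Pi^{\,N}$. We have just shown that these subsets have the finite intersection property. Hence one choice of points satisfies (6.4) for all $f\in\mathcal H$.

The function $g=f-(I-T)^{1/2}f$ satisfies $\|g\|^2\le\langle Tf,f\rangle$, because $(1-\sqrt{1-t})^2\le t$ on $[0,1]$. Applying (P1) to $g$ and using (6.2), we deduce from (6.4) that
$$\|f\|^2\le C\Big(\sum_{z\in Y}|f(z)|^2+\sum_{\Pi,l}|f(w_{\Pi,l})|^2\Big).$$
Multiplicities are bounded, and (P1) gives the upper bound. So $X=Y\cup\{w_{\Pi,l}\}$ is a set of sampling.

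*Step 4: The density.* By Lemma 6.1, (6.3) and $M\ge\delta V$,
$$D^+(X)\le e^{d\tau}\,\frac{N+(S+\gamma)M}{V}\le e^{d\tau}\Big(\frac\kappa{m^2}-\gamma\delta+\frac{N_0(m)+1}{V}\Big).$$
The gain $\gamma\delta$ does not depend on $\tau$, $m$ or $\ell$. Choose $\tau$ close to $0$ and $m$ close to $1$, and then take $\ell$ large. This gives $D^+(X)<\kappa$. ∎

### 6.4. Proof of Theorem 1.2

We verify (6.1) for $F=\{o,z_s\}$, where $z_s=(0,e^s)$ and $s>0$ is small.

Use polar coordinates at $o$, and let $\vartheta$ be the angle with the upward direction. Then
$$y^d=(\cosh r-\sinh r\cos\vartheta)^{-d}.$$
This function is harmonic, so its mean over each sphere is $1$. The kernel $k_o=h(r)$ is radial, and therefore $\kappa^{-1}\int|k_o|^2y^d\,d\mu=1$.

Let $e_s$ be the normalized component of $k_{z_s}$ orthogonal to $k_o$. Since the kernel is smooth, $s\mapsto k_{z_s}$ is differentiable in norm. Its derivative at $s=0$ is $-h'(r)\cos\vartheta$. This function is not zero, and it is orthogonal to $k_o$. Hence $e_s$ converges, in norm and pointwise, to a unit vector $e$ proportional to $h'(r)\cos\vartheta$.

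For $r>0$, the function $u\mapsto(\cosh r-u\sinh r)^{-d}$ has positive Taylor coefficients. Its even part is therefore strictly increasing in $u^2$. By Chebyshev's correlation inequality, the spherical mean of $y^d\cos^2\vartheta$ is strictly larger than that of $\cos^2\vartheta$. Thus $\int|e|^2y^d\,d\mu>1$.

By Fatou's lemma, for small $s$,
$$\int p_F\,y^d\,d\mu=1+\int|e_s|^2y^d\,d\mu>1+e^{ds}.$$
This is (6.1), and Propositions 3.1 and 6.3 complete the proof. ∎

## 7. Wavelets

Let $d=1$ and $c(z,w)=\langle\psi_w,\psi_z\rangle$. We call the unit vector $\psi$ *regular* if $\psi/\xi\in L^2$, the function $c$ is of class $C^2$, and
$$\int_{\mathbb H}\ \sup_{v\in B(w,1)}|c(v,o)|\ y_w^{1/2}\,d\mu(w)<\infty .\tag{7.1}$$
Normalized Schwartz functions supported in $[0,\infty)$ are regular. So are the normalized Laguerre wavelets $\xi^{\alpha/2}e^{-\xi}L_n^\alpha(2\xi)$ with $\alpha>1$, because they satisfy
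$$|c(z,o)|\le C\big(y/((1+y)^2+x^2)\big)^{(\alpha+1)/2}.$$
For $n\ge1$ they generate the higher hyperbolic Landau levels, and Theorem 1.3 applies to them.

*Proof of Theorem 1.3.* Write $\kappa=\kappa_\psi$, and let $D$ be multiplication by $1/(C_\psi\xi)$. By Plancherel's theorem in $x$, the transform $Uf(z)=\sqrt\kappa\,\langle f,\psi_z\rangle$ satisfies
$$\int|Uf|^2d\mu=\|f\|^2,\qquad\int|Uf|^2\,y\,d\mu=\|D^{1/2}f\|^2 .\tag{7.2}$$
Its range has the reproducing kernel $\kappa c$, which satisfies (P0).

Schur's test with the weight $y^{1/2}$ and (7.1) give (P1). The same test shows that the entries of a Gram matrix with $\operatorname{dist}(z,w)\ge R$ form a matrix of norm $o(1)\,n(X)$ as $R\to\infty$. This gives (P2).

By Proposition 6.3 it suffices to prove the following: if (6.1) fails for every independent $F$, then $\psi=K\xi^ae^{-b\xi}$.

*Step 1: Two identities.* Define the Hermitian kernels
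$$J(z,w)=\langle D\psi_w,\psi_z\rangle,\qquad q(z,w)=J(z,w)-\tfrac12(y_z+y_w)\,c(z,w).$$
Then $J(z,z)=y_z$ and $q(z,z)=0$. For points $z_1,\dots,z_n$ write $c_{ij}=c(z_i,z_j)$, and similarly for other kernels. Let $G=(c_{ij})$ and
$$\Delta_n=\operatorname{tr}\big(\operatorname{adj}(G)\,(q_{ij})\big).$$
If $\det G>0$, then by (7.2) $\Delta_n/\det G$ is the left-hand side of (6.1) minus its right-hand side. If $\det G=0$, then $\Delta_n=0$, because $\ker G\subset\ker(J_{ij})$. Hence $\Delta_n\le0$ everywhere.

Polarization of (7.2) gives, with absolute convergence,
$$\kappa\int q(z,v)\,c(v,w)\,d\mu(v)=\tfrac12\big(J(z,w)-y_z\,c(z,w)\big).\tag{7.3}$$
So the integral of $\Delta_2=-2\operatorname{Re}(q_{12}c_{21})$ over $z_2$ vanishes, and therefore $\Delta_2\equiv0$. It follows that
$$\Delta_3=2\operatorname{Re}\,(q_{12}c_{23}c_{31}+c_{12}q_{23}c_{31}+c_{12}c_{23}q_{31}).$$
By (7.2) and (7.3),
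$$\kappa\int\Delta_3\,d\mu(z_3)=2\operatorname{Re}(q_{12}c_{21}+c_{12}q_{21})=0 .$$
Hence also $\Delta_3\equiv0$.

*Step 2: A cocycle.* Near $(o,o)$ we have $c\ne0$. There $\Delta_2=0$ means that $q=i\theta c$ with $\theta$ real, continuous and antisymmetric. The identity $\Delta_3=0$ becomes
$$(\theta_{12}+\theta_{23}+\theta_{31})\operatorname{Im}(c_{12}c_{23}c_{31})=0 .$$

Let $\varphi(z,z')=\arg c(z,z')$, which is small near $(o,o)$. On the diagonal, $\varphi_x=y^{-1}\int\xi|\psi|^2d\xi$, and $\varphi_y$ does not depend on $x$. Differentiating along the diagonal, we get
$$\varphi_{xy'}-\varphi_{yx'}=-y^{-2}\int\xi|\psi|^2d\xi\ne0 .$$
So the mixed Hessian of $\varphi$ does not vanish near $(o,o)$. Consequently $\varphi_{12}+\varphi_{23}+\varphi_{31}$ cannot vanish on an open set of triples near $o$. By continuity,
$$\theta_{12}+\theta_{23}+\theta_{31}=0\qquad\text{for all triples near }o .$$

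Moreover $\theta(gz,gw)=s\,\theta(z,w)$ for $g(z)=sz+(x,0)$. Thus $x\mapsto\theta((x,1),o)$ is locally additive and equals $\beta x$ for some real $\beta$. The function $\gamma(y)=\theta((0,y),o)$ satisfies $\gamma(yy')=y'\gamma(y)+\gamma(y')$. By symmetry in $y$ and $y'$, $\gamma(y)=\gamma_0(y-1)$. Altogether, near $o$,
$$J(z,o)=\zeta(z)\,c(z,o),\qquad\zeta(z)=\tfrac12(1+y)+i\beta x+i\gamma_0(y-1).$$

*Step 3: Identification of $\psi$.* By definition,
$$J(z,o)=C_\psi^{-1}y^{1/2}\int_0^\infty\psi(\xi)\overline{\psi(y\xi)}\,e^{ix\xi}\,\frac{d\xi}\xi .$$
Hence $\partial_xJ=iC_\psi^{-1}c$, and so $\zeta\,\partial_xJ=iC_\psi^{-1}J$ near $o$.

For $y=1$, the function $J$ is the Fourier transform of a probability density, so $|J|<1$ for $x\neq0$. This excludes $\beta\ge0$. We obtain $J(z,o)=K(y)\,\zeta(z)^{-\alpha}$ near $o$, with $\alpha=-1/(\beta C_\psi)>0$.

Put $b=(\frac12-i\gamma_0)/|\beta|$. As a function of $x$, $\zeta^{-\alpha}$ is a multiple of
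$$\int_0^\infty\xi^{\alpha-1}e^{-(b+\bar by)\xi}e^{ix\xi}\,d\xi .$$
Two functions in $L^1(0,\infty)$ whose Fourier transforms agree on an interval are equal. So $\phi(\xi)=\psi(\xi)\,\xi^{-\alpha/2}e^{b\xi}$ has the property that $\phi(\xi)\overline{\phi(y\xi)}$ is almost everywhere constant in $\xi$, for each $y$ near $1$.

Thus $|\phi|$ is constant and $\phi$ is an eigenfunction of all dilations. This means $\phi=K\xi^{i\sigma}$ with $\sigma\in\mathbb R$, and $\psi=K\xi^{\alpha/2+i\sigma}e^{-b\xi}$. ∎

## 8. Proofs of the fundamental lemmas

### 8.1. Proof of Lemma 5.1

After shifting the index we may assume that $s\in[-\tau,0]$. Let $\ell^2_\omega$ be the Hilbert space with norm $\|c\|_\omega^2=\sum\omega(j\tau)|c_j|^2$. This expression is equivalent to the last sum in the lemma, uniformly in $s$. Put
$$\theta_j=(1+|j|)^{-1}\quad(j\le0),\qquad\theta_j=\exp(-e^{(j-1)\tau})\quad(j\ge1).$$
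Then $\sum\theta_j^2/\omega(j\tau)<\infty$.

For $c\in\ell^2_\omega$, the estimates (2.3) give, with convergence in $L^2(\Lambda_0)$,
$$U(\lambda):=\sum_jc_jK_{i\lambda}(e^{s_j})=a(\lambda)G(\lambda)+a(-\lambda)G(-\lambda)+E(\lambda),\tag{8.1}$$
where $G(\lambda)=\sum_{j\le0}c_je^{i\lambda s_j}$. The remainder $E$ is holomorphic in the half-strip, and $|E|\le C\sum\theta_j|c_j|$ on $\Lambda_0$.

*Step 1: An estimate with a compact error.* Since $|\Lambda_0|>2\pi/\tau$, there is a smooth $\chi$ supported in $\Lambda_0$ with $\sum_n\chi(\lambda+2\pi n/\tau)=1$. For $k\le0$ we obtain from (8.1)
$$c_k=\frac\tau{2\pi}\int\chi\,G\,e^{-i\lambda s_k}d\lambda=\frac\tau{2\pi}\int\frac\chi a\,(U-E)\,e^{-i\lambda s_k}d\lambda-\sum_{j\le0}c_j\,r(s_j+s_k),$$
where
$$r(t)=\frac\tau{2\pi}\int\chi(\lambda)\frac{a(-\lambda)}{a(\lambda)}e^{-i\lambda t}d\lambda .$$
The function $r$ decays rapidly, so $\sum_{k\le0}|r(s_j+s_k)|^2\le C\theta_j^2$ for $j\le0$. With Bessel's inequality this yields
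$$\Big(\sum_{k\le0}|c_k|^2\Big)^{1/2}\le C\|U\|_{L^2(\Lambda_0)}+C\sum_j\theta_j|c_j| .\tag{8.2}$$

*Step 2: Uniqueness.* We show that $U=0$ on $\Lambda_0$ implies $c=0$.

The function $G(\lambda)$ is holomorphic in the lower half-plane, and $G(-\lambda)$ is holomorphic in the upper half-plane. Both converge to their boundary values in $L^2_{\rm loc}$. On $\Lambda_0$ we have
$$G(\lambda)=-\frac{a(-\lambda)G(-\lambda)+E(\lambda)}{a(\lambda)},$$
and the right-hand side is holomorphic just above $\Lambda_0$. By Morera's theorem, $G$ continues holomorphically across the interior of $\Lambda_0$.

Now $e^{-i\lambda s}G(\lambda)$ is a power series in $e^{-i\lambda\tau}$, and the interior of $\Lambda_0$ covers a full period. So this series has no singularity on the unit circle, and $c_j$ decays exponentially as $j\to-\infty$. By (8.1), $U$ is then real analytic on $(0,\infty)$, and hence vanishes there.

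Moreover $\sum|c_j|K_0(e^{s_j})<\infty$, because $K_0(e^t)=O(1+|t|)$ for $t\le0$. By (2.2), $U$ is therefore the cosine transform of the continuous integrable function $\sum_jc_j\exp(-e^{s_j}\cosh u)$. This function must vanish identically. In other words, the finite measure $\sum_jc_j\exp(-e^{s_j})\,\delta_{e^{s_j}}$ has Laplace transform zero. Hence $c=0$.

*Step 3: Compactness.* Suppose that the lemma fails. Then there are $j_0\in\mathbb N$, $\eta>0$, and sequences $s^{(n)}\in[-\tau,0]$ and $c^{(n)}$ with $\|c^{(n)}\|_\omega=1$ such that
$$\sum_{j\le j_0}|c_j^{(n)}|^2>n\,\|U^{(n)}\|_{L^2(\Lambda_0)}^2+\eta .$$
The left-hand side is bounded, so $U^{(n)}\to0$. Pass to a subsequence along which $s^{(n)}\to s$ and $c^{(n)}\to c$ weakly.

By (8.1), $U^{(n)}$ converges weakly to the function $U$ associated with $s$ and $c$. Step 2 gives $c=0$. Hence each coordinate $c_j^{(n)}$ tends to zero, and so does $\sum\theta_j|c_j^{(n)}|$. By (8.2), $\sum_{j\le j_0}|c_j^{(n)}|^2\to0$, which is a contradiction. ∎

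### 8.2. Proof of Lemma 6.2

A real polynomial is *stable* if it has no zeros with all variables in the open upper half-plane. We say that $z\in\mathbb R^n$ lies *above the roots* of $p$ if $p>0$ on $z+[0,\infty)^n$. Put $\Phi_p^i=\partial_ip/p$. We use the following facts from [13, Sections 3–5].

**(a)** Let $H$ be Hermitian and $B_i\ge0$. The polynomial $\det(H+\sum z_iB_i)$ is stable unless it is zero, and the operators $1+\partial_i$ preserve stability. If the $v_i$ are independent and finitely supported, with $\mathbb E\,v_iv_i^*=B_i$, then
$$\mathbb E\det\Big(H+\sum v_iv_i^*\Big)=\prod_i(1+\partial_i)\det\Big(H+\sum z_iB_i\Big)\Big|_{z=0}.$$

**(b)** The characteristic polynomials of the outcomes of $\sum v_iv_i^*$ form an interlacing family. In particular, their expectation has only real roots, and the least eigenvalue of some outcome is at least its least root.

**(c)** Above the roots of a stable polynomial, each $\Phi_p^i$ is nonnegative, and it is nonincreasing and convex in each variable.

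Choose $\delta\in(0,1)$ with $m\le(1-\delta)^4$, and put
$$t=\delta(1-\delta),\qquad c=\delta t,\qquad\phi=(1-\delta)^2/\delta,\qquad N_0=\lceil\delta^{-3}\rceil .$$
Let $v_{j,l}$ be independent copies of $v_j$. The matrix $T$ is a sum of deterministic matrices of rank one. By (a) and (b) it suffices to prove, for every $x\le c$, that
$$\prod_j(1+\partial_j)^Np_0\,\Big|_{z=0}>0,\qquad p_0(z)=\det\Big(T-xI+\sum_jz_jA_j/N\Big).\tag{8.3}$$

We start at $z=(tN,\dots,tN)$. There the matrix in (8.3) is at least $(t-c)I=\delta(1-\delta)^2I$. So $z$ is above the roots of $p_0$, and
$$\Phi^i_{p_0}(z)\le\frac m{\delta(1-\delta)^2}\le\phi\qquad\text{for all }i .$$

We apply the factors $1+\partial_j$ one at a time. At each step we update $z$ so that it stays above the roots and none of the numbers $\Phi^i(z)$ increases.

Let $p$ be the current polynomial and $\tilde p=(1+\partial_j)p=p\,(1+\Phi_p^j)$. Every point above the roots of $p$ is above those of $\tilde p$, and at such a point
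$$\Phi_{\tilde p}^i=\Phi_p^i+\frac{\partial_j\Phi_p^i}{1+\Phi_p^j}.\tag{8.4}$$
As a polynomial in its $j$-th variable, $p$ has real roots $r_l<z_j$, and $\Phi_p^j(z)=\sum_l(z_j-r_l)^{-1}$. There are two cases.

**Case I: $z_j-r_l<1$ for some $l$.** We leave $z$ unchanged. By (8.4) and (c), no $\Phi^i$ increases. Since $\partial_j\Phi_p^j(z)\le-1$ and $1+\phi\le1/\delta$, the number $\Phi^j$ decreases by at least $\delta$. It starts below $1/\delta$, stays nonnegative and never increases. So this case occurs at most $\delta^{-2}$ times for each $j$.

**Case II: $z_j-r_l\ge1$ for all $l$.** We replace $z$ by $z'=z-\delta e_j$. On $z+[0,\infty)^n$ we have $\Phi_p^j\le\phi<1/\delta$. So at each point of this orthant, the roots in the $j$-th variable are more than $\delta$ away. Hence $z'$ is above the roots of $p$.

By the assumption of this case,
$$1+\Phi_p^j(z')\le1+\frac\phi{1-\delta}=\frac1\delta .$$
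Now (8.4), monotonicity and convexity give
$$\Phi_{\tilde p}^i(z')\le\Phi_p^i(z')+\delta\,\partial_j\Phi_p^i(z')\le\Phi_p^i(z).$$

When all factors have been applied, each coordinate of $z$ has decreased by at least $\delta(N-\delta^{-2})\ge tN$. So the origin is above the roots of the final polynomial, and (8.3) follows. ∎

## 9. Summary and outlook

In hyperbolic space the Plancherel measure separates sampling from interpolation for lattices, but it gives no such bound for general sets. For interpolation there is no upper bound on the density at all. For regular wavelets, the rate $\kappa_\psi$ can be a necessary density for frames only within the Cauchy family. Several questions are left open.

(a) Our proof gives a strict but possibly small deficit $\kappa-D^+(X)$. We have not determined the infimum of the densities of sets of sampling, nor whether it is positive.

(b) The Riesz bounds in Theorem 1.1 come from a compactness argument. How fast must they deteriorate as the density grows?

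(c) We expect similar results on all symmetric spaces of noncompact type. In higher rank the exponential potential would have to be replaced by an operator in several variables.
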